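\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\mathrm{vol}}
\begin{document}
\title{Regularity of optimal transportation on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether smooth marginals have a continuous optimal map when the cost is the square of a sub-Riemannian distance. We show that continuity for arbitrary smooth marginals forces every tangent cone to split over a Euclidean quotient, and that this happens only on Riemannian manifolds. Every other sub-Riemannian manifold therefore carries smooth positive marginals with no continuous optimal map; on the Heisenberg groups they exist on every pair of domains. In the opposite direction, we prove that on any closed sub-Riemannian manifold, smooth marginals which are sufficiently close have a unique optimal map, and that it is a smooth diffeomorphism. Neither result requires a hypothesis on the rank, the step or the singular geodesics.
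\end{abstract}

\section{Introduction}

Let $M$ be a connected smooth manifold of dimension $n$ with a sub-Riemannian distance $d$, and set $c=d^2/2$. Given probability measures $\mu$ and $\nu$ on $M$, Monge's problem is to minimize
\begin{equation*}
\int_M c(x,T(x))\,d\mu
\end{equation*}
over Borel maps $T$ with $T_\#\mu=\nu$. In Kantorovich's relaxation one minimizes $\int c\,d\gamma$ over \emph{plans}, that is, measures $\gamma$ on $M\times M$ with marginals $\mu$ and $\nu$. When $\mu$ has no atoms the two infima agree, so an optimal map $T$ induces an optimal plan $(\mathrm{id},T)_\#\mu$.

Optimal maps were constructed by Brenier \cite{bren} in Euclidean space and by McCann \cite{mc} on Riemannian manifolds. The sub-Riemannian theory began with the existence theorem of Ambrosio and Rigot \cite{ar} on the Heisenberg groups. Agrachev and Lee \cite{al} and Figalli and Rifford \cite{fr} extended it under hypotheses which control the singular minimizing geodesics. These maps are approximately differentiable almost everywhere \cite{fr}, which is enough for a Jacobian equation and for interpolation inequalities \cite{br}.

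On Riemannian manifolds, much more is known. After Caffarelli's work on the Euclidean case \cite{caf}, Ma, Trudinger and Wang \cite{mtw} found a curvature condition leading to smoothness. Loeper \cite{loeper} and Figalli, Rifford and Villani \cite{frv} showed that its weak form is necessary for continuity, and a recent preprint \cite{oa} shows that it is sufficient on closed manifolds. Without it, one still has smoothness for nearby marginals \cite{del} and partial regularity \cite{df}; see \cite{cllw} for the size of the singular set in the Euclidean case. In the sub-Riemannian setting, to our knowledge, it has remained open since \cite{ar} whether smooth positive marginals give a continuous optimal map, even on the first Heisenberg group.

Two difficulties stand in the way. The cost is not smooth on the diagonal, and singular geodesics can destroy even its semiconcavity elsewhere, so there is no curvature tensor to examine in general. Moreover, the equation for the potential is not elliptic at points which the map leaves fixed, so the usual implicit function theorem cannot be applied near the identity.

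Our approach to the first difficulty comes from Pass \cite{pass}, who considered a source of larger dimension than the target. He observed that regularity for arbitrary marginals requires a convexity property, that this convexity forces a linear structure, and that the linear structure makes the cost factor through a quotient map $Q$. A sub-Riemannian manifold has a similar mismatch: its points have $n$ coordinates but can move in only $m$ directions. Accordingly, each tangent cone comes with a map $Q:\R^n\to\R^m$. We show that continuity of optimal maps confines certain contact sets to lines and then makes them fill those lines. This makes the cost split along $Q$, which is impossible when $m<n$. The conclusion, Theorem \ref{main}, is that near any point where $m<n$, every smooth marginal $\mu$ can be modified to a smooth marginal $\nu$ for which no optimal map is continuous. On the Heisenberg groups, no choice of domains removes the obstruction (Theorem \ref{heis}).

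A positive result must therefore restrict the marginals. We prove in Theorem \ref{smooth} that on every closed sub-Riemannian manifold, smooth marginals which are close in a sufficiently high $C^r$ norm have a unique optimal plan, induced by a smooth diffeomorphism. The reason is that the linearized equation is an average of sub-Laplacians, each transported by a diffeomorphism, and so satisfies a uniform subelliptic estimate. This theorem applies also where the existence theorems quoted above do not.

Several ingredients are borrowed. Detecting discontinuities by letting the target approach two atoms is due to Ma, Trudinger and Wang \cite{mtw} and Loeper \cite{loeper}; see also \cite[Chapter 12]{v}. The last step of our splitting argument follows the classical splitting theorem for nonnegative curvature. Tangent cones were used to rule out curvature-dimension bounds by Rizzi and Stefani \cite{rs}, among others. Khesin and Lee \cite{kl} used the sub-Laplacian to prove a nonholonomic Moser theorem and described the associated geometry on densities. Our commutator estimates are in the manner of Kohn and Nirenberg \cite{kn}.

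Section 2 collects definitions and the facts we quote. Section 3 treats arbitrary marginals, and Section 4 treats nearby marginals.

\section{Definitions and preliminary facts}

Throughout, $X_1,\dots,X_k$ are smooth vector fields on $M$ satisfying the following condition.\\
\\
\textbf{(H)}: The $X_j$ and their iterated brackets span $T_xM$ at every $x\in M$.\\
\\
An absolutely continuous curve $\sigma:[0,1]\to M$ is \emph{admissible}, with control $\alpha\in L^2([0,1];\R^k)$, if $\dot\sigma=\sum_j\alpha_jX_j(\sigma)$. We set
\begin{equation*}
c(x,y)=\frac12d(x,y)^2=\inf\Big\{\frac12\int_0^1|\alpha|^2dt:\ \sigma(0)=x,\ \sigma(1)=y\Big\}.
\end{equation*}
Every sub-Riemannian distance arises in this way. It is finite and induces the topology of $M$, and the infimum is attained if closed balls are compact \cite[Chapter 3]{abb}. The \emph{rank} at $x$ is the dimension of the span of the $X_j(x)$; it may vary with $x$. The structure is Riemannian when the rank is everywhere $n$.

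All measures will have compact support. We call a measure \emph{smooth} on an open set if it has a smooth, strictly positive density there. We use two standard facts \cite[Theorems 5.10 and 5.20]{v}. First, any two points $(x,y)$ and $(x',y')$ in the support of an optimal plan satisfy
\begin{equation}\label{mono}
c(x,y)+c(x',y')\le c(x,y')+c(x',y).
\end{equation}
Second, a weak limit of optimal plans supported in a fixed compact set is optimal.

Since optimal maps are not known to exist in general, we express discontinuity in terms of plans.

\begin{definition}
Let $B$ be a connected, relatively compact open set. A plan $\gamma$ \emph{tears} $B$ if there is a compact set $K\subseteq M$ such that $\gamma$ charges both $B\times K$ and $B\times(M\setminus K)$, while $\spt\gamma$ is disjoint from $\overline B\times\partial K$.
\end{definition}

Suppose such a plan is induced by a map $T$, and $\mu$ is smooth on $B$. Then there is a smooth function $\chi$ for which $\chi\circ T$ takes only the values $0$ and $1$ almost everywhere on $B$, each on a set of positive measure. Thus $T$ has no continuous representative on $B$, and no $W^{1,1}$ representative either.

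Next we describe the geometric configuration which causes tearing. For $x,y_0,y_1\in M$ and $O\subseteq M$, the \emph{contact set} $\Gamma_O(x;y_0,y_1)$ consists of those $y$ for which
\begin{equation}\label{contact}
c(z,y)-c(x,y)\ge\min_{i=0,1}\big[c(z,y_i)-c(x,y_i)\big]\qquad\text{for all }z\in O.
\end{equation}
It always contains $y_0$ and $y_1$. We write $\phi=c(\cdot,y_0)-c(\cdot,y_1)$.

\begin{definition}
A \emph{gap} for $c$ consists of points $y_0,y_1$, a compact set $K$ with $y_0\in\operatorname{int}K$ and $y_1\notin K$, a finite set $Z$, and a connected, relatively compact open set $B$ on which $\phi$ is not constant, such that
\begin{equation*}
\partial K\cap\Gamma_Z(x;y_0,y_1)=\emptyset\qquad\text{for all }x\in\overline B.
\end{equation*}
\end{definition}

\begin{remark}\label{open}
(i) Suppose that $y_0\in\operatorname{int}K$, $y_1\notin K$, and $\partial K$ misses $\Gamma_O(x;y_0,y_1)$ for a single point $x$, and that $\phi$ is constant on no neighbourhood of $x$. Failure of (\ref{contact}) at a given $z$ is an open condition on $(x,y)$. By compactness of $\partial K$, there is then a gap with $Z\subseteq O$ and with $B$ an arbitrarily small coordinate ball about $x$.

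(ii) Again by compactness, the inequalities defining a gap hold with a uniform margin. A gap for $c$ is therefore a gap for every continuous cost uniformly close to $c$ on a compact set containing the data.
\end{remark}

Finally, we recall the description of the tangent cone; see Bella\"iche \cite{bel} or \cite[Chapter 10]{abb}.

\begin{theorem}\label{cone}
Let the rank at $x_0$ be $m$. There are coordinates centred at $x_0$, integer weights $w_1=\dots=w_m=1<w_{m+1}\le\dots\le w_n$, and vector fields $\hat X_1,\dots,\hat X_k$ on $\R^n$ satisfying \textbf{(H)}, with the following properties. The $i$-th component of each $\hat X_j$ is a polynomial, homogeneous of degree $w_i-1$ under the dilations $\delta_\epsilon(x)=(\epsilon^{w_i}x_i)_i$. The distance $\hat d$ defined by the $\hat X_j$ has compact closed balls, and
\begin{equation*}
\epsilon^{-1}d(\delta_\epsilon x,\delta_\epsilon y)\to\hat d(x,y)\qquad\text{as }\epsilon\to0,
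\end{equation*}
locally uniformly on $\R^n\times\R^n$.
\end{theorem}

Let $Q:\R^n\to\R^m$ be the projection onto the first $m$ coordinates. The first $m$ components of the $\hat X_j$ are constant and, by \textbf{(H)}, form a matrix of rank $m$. The remaining components vanish at the origin. A constant orthogonal change of the frame does not affect $\hat d$. After such a change, and a linear change of the first $m$ coordinates, we may assume that
\begin{equation}\label{normal}
DQ\cdot\hat X_j=e_j\ \ (j\le m),\qquad DQ\cdot\hat X_j=0\ \text{ and }\ \hat X_j(0)=0\ \ (j>m),
\end{equation}
where $e_1,\dots,e_m$ is the standard basis of $\R^m$.

For $v\in\R^m$, let $\Phi_v$ be the time one flow of $\sum_{j\le m}v_j\hat X_j$. It is globally defined, because each component of this field depends only on coordinates of lower weight. We have $Q\circ\Phi_v=Q+v$. We write $\hat c=\hat d^{\,2}/2$.

\section{Regularity for arbitrary marginals}

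We begin by turning a gap into a pair of marginals. The target is obtained by splitting the mass of $\mu$ along a level set of $\phi$.

Fix a gap, a number $\lambda$ with $\inf_B\phi<\lambda<\sup_B\phi$, and $R$ large enough that the open set
\begin{equation*}
N=\big\{z:\min\{c(z,y_0)-\lambda,\ c(z,y_1)\}<R\big\}
\end{equation*}
contains $\overline B\cup Z\cup\{y_0,y_1\}$. Define $S=y_0$ on $N\cap\{\phi<\lambda\}$, $S=y_1$ on $N\cap\{\phi\ge\lambda\}$, and $S(z)=z$ for $z\notin N$.

\begin{proposition}\label{tear}
Suppose $\overline B\cup Z\subseteq\spt\mu$. Let $\nu_j$ be probability measures, supported in a fixed compact set, which converge weakly to $S_\#\mu$. Then for all large $j$, every optimal plan between $\mu$ and $\nu_j$ tears $B$.
\end{proposition}

\begin{proof}
Set $u(z)=\min\{0,\ c(z,y_0)-\lambda-R,\ c(z,y_1)-R\}$. On the closed set $\{y_0,y_1\}\cup(M\setminus N)$, define a continuous function $v$ by $v(y_0)=\lambda+R$, $v(y_1)=R$ and $v=0$ off $N$. Then $u(z)+v(y)\le c(z,y)$, with equality when $y=S(z)$. Equality therefore holds on the support of every optimal plan $\gamma$ between $\mu$ and $S_\#\mu$.

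For $z\in N$ we have $u(z)<0$. Equality at $(z,y)$ then requires either $y=y_0$ and $\phi(z)\le\lambda$, or $y=y_1$ and $\phi(z)\ge\lambda$. As $\spt\gamma$ projects onto $\spt\mu$, it contains a point of $B\times\{y_0\}$, a point of $B\times\{y_1\}$ and, for each $z\in Z$, a point $(z,y_{i(z)})$.

Suppose now that, along a subsequence, there are optimal plans $\gamma_j$ between $\mu$ and $\nu_j$ which do not tear $B$. We may assume that they converge to a plan $\gamma$ as above. Every point of $\spt\gamma$ is a limit of points of $\spt\gamma_j$, so for large $j$ the plan $\gamma_j$ charges the open sets $B\times\operatorname{int}K$ and $B\times(M\setminus K)$. Since it does not tear $B$, its support meets $\overline B\times\partial K$. Along a further subsequence, these points of intersection converge to some $(x,y)\in\overline B\times\partial K$. Passing to the limit in (\ref{mono}) gives
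\begin{equation*}
c(x,y)+c(z,y_{i(z)})\le c(x,y_{i(z)})+c(z,y)\qquad\text{for all }z\in Z.
\end{equation*}
Hence $y\in\Gamma_Z(x;y_0,y_1)$, contrary to the definition of a gap.
\end{proof}

It remains to find gaps, and we look for them in the tangent cone. The \emph{defect}
\begin{equation*}
e(x,y)=\hat c(x,y)-\frac12|Qx-Qy|^2
\end{equation*}
measures the failure of the cost to factor through $Q$.

\begin{lemma}\label{defect}
We have $e(x,y)\ge0$, with equality if and only if $y=\Phi_{Qy-Qx}(x)$.
\end{lemma}

\begin{proof}
By (\ref{normal}), an admissible curve from $x$ to $y$ satisfies $\frac{d}{dt}Q\sigma=(\alpha_1,\dots,\alpha_m)$. Jensen's inequality gives $\int_0^1|\alpha|^2\ge|Qx-Qy|^2$, with equality exactly when $\alpha$ is the constant $(Qy-Qx,0)$. Since minimizers exist, the lemma follows.
\end{proof}

By a \emph{line} we mean a curve $\ell(t)=\Phi_{tv}(p)$, $t\in\R$, with $|v|=1$. Lemma \ref{defect} gives $\hat d(\ell(s),\ell(t))=|s-t|$. The next lemma plays the part of linearity in Pass's argument. It requires no differentiability of $\hat c$.

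\begin{lemma}\label{linear}
Let $\ell$ be a line, and let $x=\ell(a)$, $y_0=\ell(t_0)$ and $y_1=\ell(t_1)$, where $a\in\R$ and $t_0<t_1$. Then, for the cost $\hat c$,
\begin{equation*}
\Gamma_{\R^n}(x;y_0,y_1)\subseteq\ell([t_0,t_1]).
\end{equation*}
\end{lemma}

\begin{proof}
Let $y$ be in the contact set and let $q\in\R^m$. We test (\ref{contact}) with the point $z=\Phi_{Qx+q-Qy}(y)$. It satisfies $Qz=Qx+q$ and $e(z,y)=0$, and we also have $e(x,y_i)=0$ and $e(z,y_i)\ge0$. Expanding the squares and cancelling $\frac12|q|^2+q\cdot Qx$ from both sides, we obtain
\begin{equation*}
e(x,y)+q\cdot Qy\le\max_{i=0,1}\,q\cdot Qy_i.
\end{equation*}
The choice $q=0$ gives $e(x,y)=0$. As $q$ is arbitrary, $Qy$ lies on the segment joining $Qy_0$ to $Qy_1$; that is, $Qy=Q\ell(t)$ for some $t\in[t_0,t_1]$. Lemma \ref{defect} now yields $y=\Phi_{(t-a)v}(x)=\ell(t)$.
\end{proof}

Define $\Pi:\R^n\to Q^{-1}(0)$ by $\Pi(x)=\Phi_{-Qx}(x)$.

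\begin{proposition}\label{split}
If $\hat c$ has no gap, then for all $x,y\in\R^n$,
\begin{equation}\label{pyth}
\hat d(x,y)^2=|Qx-Qy|^2+\hat d(\Pi x,\Pi y)^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix a line $\ell(t)=\Phi_{tv}(p)$, numbers $t_0<t<t_1$ and $a\in\R$. Define $x$, $y_0$ and $y_1$ as in Lemma \ref{linear}, and let $K$ be the closed $\hat d$-ball of radius $t-t_0$ about $y_0$. Then $y_0\in\operatorname{int}K$ and $y_1\notin K$. The function $\phi$ is strictly increasing along $\ell$, so it is constant on no neighbourhood of $x$.

By Remark \ref{open}(i), $\partial K$ must meet $\Gamma_{\R^n}(x;y_0,y_1)$. By Lemma \ref{linear}, the only possible point of intersection is $\ell(t)$. Hence, for every $z\in\R^n$, the function
\begin{equation*}
G(s)=\hat c(z,\ell(s))-\frac12(s-a)^2=e(z,\ell(s))+\big(a-v\cdot(Qz-Qp)\big)s+\text{const}
\end{equation*}
satisfies $G(t)\ge\min\{G(t_0),G(t_1)\}$.

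This holds for every $a$, so for a given $z$ we may choose $a$ to make $G(t_0)=G(t_1)$. The inequality then says that $e(z,\ell(t))$ lies on or above the chord joining the values at $t_0$ and $t_1$. Thus $s\mapsto e(z,\ell(s))$ is concave on $\R$. It is also nonnegative, and is therefore constant.

We conclude that $e(z,\Phi_v(y))=e(z,y)$ for all $z$, $y$ and $v\in\R^m$. Since $e$ is symmetric, $e(x,y)=e(\Pi x,\Pi y)=\hat c(\Pi x,\Pi y)$, which is (\ref{pyth}).
\end{proof}

\begin{corollary}\label{hasgap}
If $m<n$, then $\hat c$ has a gap.
\end{corollary}

\begin{proof}
Otherwise (\ref{pyth}) holds. Choose $y\ne0$ with $Qy=0$, and a minimizing curve $\sigma$ from $0$ to $y$. As $\Pi$ fixes $0$ and $y$, for each $t$ we have
\begin{equation*}
\hat d(0,y)=\hat d(0,\sigma(t))+\hat d(\sigma(t),y)\ge\hat d(0,\Pi\sigma(t))+\hat d(\Pi\sigma(t),y)\ge\hat d(0,y).
\end{equation*}
The first inequality is strict unless $Q\sigma(t)=0$. So $Q\sigma\equiv0$, and the controls $\alpha_1,\dots,\alpha_m$ vanish almost everywhere. Thus $\dot\sigma=\sum_{j>m}\alpha_j\hat X_j(\sigma)$. These fields vanish at the origin by (\ref{normal}), and uniqueness for this differential equation gives $\sigma\equiv0$, a contradiction.
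\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{main}
Suppose the rank at $x_0\in M$ is less than $n$. Let $\mu$ be a probability measure which is smooth on an open set $W\ni x_0$. Then there is a probability measure $\nu$, smooth on $W$ and equal to $\mu$ outside a compact subset of $W$, such that every optimal plan between $\mu$ and $\nu$ tears an open set $B\subseteq W$. In particular, no optimal map from $\mu$ to $\nu$ is continuous on $W$.
\end{theorem}

\begin{proof}
We may shrink $W$ to a relatively compact coordinate neighbourhood of $x_0$. By Corollary \ref{hasgap}, $\hat c$ has a gap. By Theorem \ref{cone} and Remark \ref{open}(ii), its image under $\delta_\epsilon$ is a gap for $c$ when $\epsilon$ is small.

All the data of this gap lie within distance $O(\epsilon)$ of $x_0$. We therefore have $\lambda=O(\epsilon^2)$ and may take $R=O(\epsilon^2)$, so that $N$ lies in a $d$-ball of radius $O(\epsilon)$ about $x_0$. Fix $\epsilon$ small enough that $\overline N$ is a compact subset of $W$.

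Choose $\chi\in C_c^\infty(W)$ with $0\le\chi\le1$ and $\chi=1$ on $N$. The measure $S_\#\mu-(1-\chi)\mu$ is nonnegative and compactly supported in $W$. Mollifying it gives measures $\eta_j$ of the same mass, with smooth nonnegative densities supported in a fixed compact subset of $W$, which converge to it weakly. Set
\begin{equation*}
\nu_j=\Big(1-\frac1j\Big)\big((1-\chi)\mu+\eta_j\big)+\frac1j\,\mu.
\end{equation*}
Each $\nu_j$ is smooth on $W$ and equals $\mu$ outside a compact subset of $W$, and $\nu_j\to S_\#\mu$. By Proposition \ref{tear}, we may take $\nu=\nu_j$ with $j$ large.
\end{proof}

\begin{corollary}\label{riem}
Let $M$ be closed and let $\mu$ be smooth on $M$. If there is a continuous optimal map from $\mu$ to every smooth $\nu$ in some total variation neighbourhood of $\mu$, then the structure is Riemannian.
\end{corollary}

\begin{proof}
Otherwise, apply Theorem \ref{main} with $\mu(W)$ small.
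\end{proof}

The question of continuity for arbitrary smooth marginals is thus reduced to the Riemannian one studied in \cite{loeper,frv,oa}. In the simplest case the gap can be written down.

\begin{example}
On $\R^3$, let $X_1=\partial_1-\frac12x_2\partial_3$ and $X_2=\partial_2+\frac12x_1\partial_3$. This is the first Heisenberg group, and it is its own tangent cone. Take $x=0$, $y_0=(-1,0,0)$, $y_1=(1,0,0)$ and $z=(0,1,0)$. The admissible lift from $z$ of the segment joining $Qz$ to $Qy_i$ ends at height $\pm\frac12$, so $e(z,y_i)>0$. Therefore
\begin{equation*}
c(z,y_i)-c(0,y_i)>\frac12=c(z,0)-c(0,0),
\end{equation*}
and $0$ is not in the contact set. By Lemma \ref{linear}, the unit sphere about $y_0$ misses that set.
\end{example}

In Theorem \ref{main} the two marginals overlap. One might hope to recover regularity by separating their supports and imposing a convexity condition on them, as in \cite{mtw}. On the Heisenberg groups this does not help.

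Write points of such a group as $(w,h)$, with $w$ a complex vector and $h\in\R$, and normalize the fields as in the example. We use the following classical facts \cite{gav,ar}. The distance is left invariant and homogeneous under $\delta_t(w,h)=(tw,t^2h)$. If $y=(w,h)$ with $w\ne0$, then $c$ is smooth near $(0,y)$. The covector $D_xc(0,y)$ is the negative of the initial covector of the geodesic to $y$; it determines $y$, and its horizontal part is nonzero. Finally,
\begin{equation*}
c(0,y)=\frac{|w|^2\theta^2}{8\sin^2(\theta/2)},\qquad\text{where}\qquad\frac h{|w|^2}=\frac{\theta-\sin\theta}{8\sin^2(\theta/2)},\quad|\theta|<2\pi.
\end{equation*}
The last relation defines $\theta$ as a smooth function of $h$ with positive derivative. Differentiating gives $\partial_hc(0,y)=\theta$, and hence $\partial_h^2c(0,y)>0$.

\begin{theorem}\label{heis}
Let $\Omega$ and $\Omega^*$ be nonempty bounded open subsets of a Heisenberg group, and let $\mu$ be a probability measure with support $\overline\Omega$. There is a probability measure $\nu$ on $\Omega^*$, whose density is smooth and bounded away from $0$ and $\infty$, such that every optimal plan between $\mu$ and $\nu$ tears an open subset of $\Omega$.
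\end{theorem}

\begin{proof}
After a translation, $0\in\Omega$. Choose $y_0\in\Omega^*$ off the axis $\{w=0\}$, and $b>1$ such that $y_1=\delta_by_0\in\Omega^*$. Write $D_xc(0,y_0)=(p,q)$, where $p\neq0$ is the horizontal part. By homogeneity, $D_xc(0,\delta_ty_0)=(tp,q)$. In particular, $D\phi(0)\ne0$.

Let $K$ be a compact neighbourhood of $y_0$ which avoids $y_1$ and the axis. Suppose that $y\in\partial K\cap\Gamma_\Omega(0;y_0,y_1)$. Expanding (\ref{contact}) to first order at $z=0$ shows that $D_xc(0,y)$ lies on the segment from $(p,q)$ to $(bp,q)$. Hence $y=\delta_ty_0$ with $1<t<b$.

Now take $z=(\tau^2\omega,\tau)$, with $\omega$ a horizontal vector. Left invariance gives $c((0,\tau),(w,h))=c(0,(w,h-\tau))$, so the second vertical derivative $A$ of $c(\cdot,y_0)$ at $0$ is positive. Using homogeneity and Taylor's theorem, we find for $s\in[1,b]$ that
\begin{equation*}
c(z,\delta_sy_0)-c(0,\delta_sy_0)=q\tau+\tau^2\Big(s\,p\cdot\omega+\frac A{2s^2}\Big)+O(|\tau|^3).
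\end{equation*}
Choose $\omega$ so that the expression in parentheses has the same value at $s=1$ and $s=b$. It is strictly convex in $s$, so it is smaller at $s=t$. This contradicts (\ref{contact}) for small $\tau\neq0$.

By Remark \ref{open}(i) there is a gap with $\overline B\cup Z\subseteq\Omega$. Take $R$ so large that $N\supseteq\overline\Omega$; then $S_\#\mu$ is supported on $\{y_0,y_1\}\subseteq\Omega^*$. Mollify this measure, mix it with a small multiple of the uniform measure on $\Omega^*$, and apply Proposition \ref{tear}.
\end{proof}

The proof also shows that the weak Ma--Trudinger--Wang condition fails at every pair of points of a Heisenberg group at which the cost is smooth.

\section{Regularity for nearby marginals}

By Corollary \ref{riem}, closeness of the marginals in total variation does not ensure continuity. We now show that closeness in a high $C^r$ norm does. In this section $M$ is closed. We fix an auxiliary Riemannian metric, with volume measure $\vol$, and identify smooth measures with their densities. We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s(M)$.

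Let $H(x,p)=\frac12\sum_j\langle p,X_j(x)\rangle^2$. Its Hamiltonian flow on $T^*M$ is complete, since each $\langle p,X_j\rangle$ stays bounded and so $p$ grows at most exponentially. For $u\in C^\infty(M)$, let $F^u_t(x)\in M$ be the base point at time $t$ of the trajectory starting from $(x,du(x))$.

\begin{definition}
We say that $u$ is \emph{regular} if $F_t^u$ is a diffeomorphism of $M$ for every $t\in[0,1]$.
\end{definition}

This condition is open in the $C^2$ topology. The function $u=0$ is regular, with $F^0_t=\mathrm{id}$. If $u$ is regular, the method of characteristics gives a smooth function $u_t(x)$ on $[0,1]\times M$, equal to $u$ at $t=0$, such that
\begin{equation}\label{hj}
\partial_tu_t+\frac12\sum_j(X_ju_t)^2=0,\qquad\partial_tF_t^u=\Big(\sum_j(X_ju_t)X_j\Big)\circ F_t^u.
\end{equation}
The next lemma is the usual calibration argument.

\begin{lemma}\label{calib}
If $u$ is regular and $(F^u_1)_\#\mu=\nu$, then $F_1^u$ induces the unique optimal plan between $\mu$ and $\nu$.
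\end{lemma}

\begin{proof}
Along an admissible curve $\sigma$ with control $\alpha$, (\ref{hj}) gives
\begin{equation*}
\frac d{dt}u_t(\sigma(t))=\frac12|\alpha|^2-\frac12\sum_j\big(\alpha_j-X_ju_t(\sigma)\big)^2.
\end{equation*}
Hence $u_1(y)-u(x)\le c(x,y)$. Since minimizing curves exist, equality holds if and only if $y=F_1^u(x)$. Integrating against an arbitrary plan gives the result.
\end{proof}

Fix a smooth probability measure $\nu$. For regular $u$, let $\rho(u)$ be the density of the pullback $(F_1^u)^*\nu$. Then $\rho$ is a nonlinear differential operator of second order, with $\rho(u)>0$ and $\int\rho(u)\,d\vol=1$. By Lemma \ref{calib}, our task is to solve $\rho(u)=\mu$.

Consider the vector fields
\begin{equation*}
Y_{j,t}=(F_t^u)^*X_j,\qquad U_{j,t}=\sqrt{\rho(u)}\;Y_{j,t}.
\end{equation*}
The adjoint of a vector field $U$ in $L^2(\vol)$ is $U^*=-U-\operatorname{div}U$.

\begin{lemma}\label{lin}
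If $u$ is regular, then $D\rho(u)\varphi=-L_u\varphi$, where
\begin{equation*}
L_u=\sum_j\int_0^1U_{j,t}^*U_{j,t}\,dt.
\end{equation*}
\end{lemma}

\begin{proof}
Replace $u$ by $u+\tau\varphi$ and differentiate at $\tau=0$. Write $F_t=F^u_t$, and let $\varphi_t$ be the derivative of $u_t$. The first equation in (\ref{hj}) gives
\begin{equation*}
\partial_t\varphi_t+\sum_j(X_ju_t)(X_j\varphi_t)=0,
\end{equation*}
so that $\varphi_t\circ F_t=\varphi$.

Let $J_t=(DF_t)^{-1}\partial_\tau F_t$, a vector field on $M$ with $J_0=0$. Variation of constants in the second equation of (\ref{hj}) gives
\begin{equation*}
\partial_tJ_t=F_t^*\Big(\sum_j(X_j\varphi_t)X_j\Big)=\sum_j(Y_{j,t}\varphi)\,Y_{j,t}.
\end{equation*}
The derivative of $F_1^*\nu$ is its Lie derivative along $J_1$. Thus $D\rho(u)\varphi=\operatorname{div}(\rho(u)J_1)$, which equals $-L_u\varphi$.
\end{proof}

At $u=0$ this operator is a sub-Laplacian. Unless the structure is Riemannian, its inverse does not recover the two derivatives lost by $\rho$. We therefore prove a tame estimate and use the Nash--Moser theorem.

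Our starting point is the following consequence of \textbf{(H)}: there are $\epsilon\in(0,1]$ and $C$ such that
\begin{equation}\label{sub}
\inf_{a\in\R}\|\psi-a\|_\epsilon^2\le C\sum_j\|X_j\psi\|_0^2\qquad\text{for all }\psi\in C^\infty(M).
\end{equation}
This combines H\"ormander's subelliptic estimate \cite{hor} with the Poincar\'e inequality \cite{jer}.

Let $\mathcal F$ be the space of smooth functions with mean zero. Fix a regular $\bar u\in\mathcal F$, and let $\mathcal O\subseteq\mathcal F$ be a small $C^4$ ball about $\bar u$. We choose it so that its elements are regular, with uniform positive upper and lower bounds on $\rho(u)$ and uniform $C^1$ bounds on $F_t^u$ and $(F_t^u)^{-1}$.

\begin{lemma}\label{tame}
For $u\in\mathcal O$ and $f\in\mathcal F$, there is a unique $\varphi\in\mathcal F$ with $L_u\varphi=f$. For every integer $s\ge0$, it satisfies
\begin{equation}\label{est}
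\|\varphi\|_s\le C_s\big(\|f\|_s+\|u\|_{C^{s+4}}\|f\|_0\big),
\end{equation}
with $C_s$ independent of $u$ and $f$.
\end{lemma}

\begin{proof}
We first establish (\ref{est}) for a smooth solution. Set
\begin{equation*}
\mathcal E(\psi)=\langle L_u\psi,\psi\rangle=\sum_j\int_0^1\|U_{j,t}\psi\|_0^2\,dt.
\end{equation*}
For each $t$, apply (\ref{sub}) to $\psi\circ(F_t^u)^{-1}$ and change variables. Composition with $F_t^u$ is uniformly bounded on $L^2$ and on $H^1$, and hence on $H^\epsilon$. Integrating in $t$ gives $\inf_a\|\psi-a\|_\epsilon^2\le C\mathcal E(\psi)$. Consequently,
\begin{equation}\label{base}
\|\psi\|_\epsilon^2\le C\big(\mathcal E(\psi)+\|\psi\|_0^2\big)\quad\text{for all }\psi,\qquad\text{and}\qquad\|\varphi\|_0\le C\|f\|_0.
\end{equation}
The second inequality gives uniqueness and the case $s=0$.

Now let $s\ge1$. Fix finitely many smooth vector fields $V_i$ spanning every tangent space, and let $P$ be a product of at most $s$ of them. For each $U=U_{j,t}$ we have
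\begin{equation}\label{comm}
[U^*U,P]=U^*[U,P]+U[U^*,P]+\big[[U^*,P],U\big].
\end{equation}
The three commutators on the right have order at most $s$. Applied to $\varphi$ in local coordinates, they are sums of terms $D^aU\,D^b\varphi$ and $D^aU\,D^{a'}U\,D^b\varphi$, with fixed smooth coefficients. In these terms $b\le s$, and the total number of derivatives is at most $s+2$.

The field $U$ is a smooth function of $t$ and the $2$-jet of $u$. Hence
\begin{equation*}
\|U\|_{C^2}\le C,\qquad\|U\|_{C^{s+2}}\le C_s(1+\|u\|_{C^{s+4}}).
\end{equation*}
The standard interpolation inequalities give $\|U\|_{C^a}\|U\|_{C^{a'}}\le C\|U\|_{C^{a+a'}}$ and, for $0\le b\le s$,
\begin{equation*}
\|U\|_{C^{s+2-b}}\|\varphi\|_b\le C_s\big(\|U\|_{C^2}\|\varphi\|_s+\|U\|_{C^{s+2}}\|\varphi\|_0\big).
\end{equation*}
Each of the three commutators applied to $\varphi$ therefore has $L^2$ norm at most $C_s\Theta$, where
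\begin{equation*}
\Theta=\|\varphi\|_s+\|u\|_{C^{s+4}}\|\varphi\|_0.
\end{equation*}

Apply (\ref{comm}) to $\varphi$ and pair the result with $P\varphi$. In the first two terms, move the leading $U^*$ and $U$ onto $P\varphi$, noting that $\|U^*P\varphi\|_0\le\|UP\varphi\|_0+C_s\|\varphi\|_s$. Summing in $j$ and integrating in $t$, we obtain
\begin{equation*}
\mathcal E(P\varphi)=\langle Pf,P\varphi\rangle+\langle[L_u,P]\varphi,P\varphi\rangle\le C_s\big(\|f\|_s\Theta+\Theta\,\mathcal E(P\varphi)^{1/2}+\Theta^2\big).
\end{equation*}
Thus $\mathcal E(P\varphi)\le C_s(\|f\|_s^2+\Theta^2)$. Using (\ref{base}) with $\psi=P\varphi$ and summing over $P$ yields
\begin{equation*}
\|\varphi\|_{s+\epsilon}\le C_s\big(\|f\|_s+\|\varphi\|_s+\|u\|_{C^{s+4}}\|\varphi\|_0\big).
\end{equation*}
For any $\kappa>0$ we have $\|\varphi\|_s\le\kappa\|\varphi\|_{s+\epsilon}+C_{s,\kappa}\|\varphi\|_0$. The middle term can therefore be absorbed, and (\ref{est}) follows from (\ref{base}).

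For existence, consider $L_u+\eta\sum_iV_i^*V_i$ with $0<\eta\le1$. This operator is elliptic and self-adjoint, and its kernel consists of the constants. The corresponding equation thus has a solution $\varphi_\eta\in\mathcal F$. The preceding argument applies with the fields $\sqrt\eta\,V_i$ adjoined to the $U_{j,t}$, and gives (\ref{est}) uniformly in $\eta$. As $\eta\to0$, a subsequence of the $\varphi_\eta$ converges in $C^\infty$ to the required solution.
\end{proof}

We use Hamilton's form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{ham}. It concerns a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. If the derivative is bijective at every point, and the family of inverses is continuous and satisfies tame estimates, then the map is locally invertible.

\begin{theorem}\label{smooth}
Let $M$ be closed, let $\nu$ be a smooth probability measure, and let $\bar u$ be regular. There are an integer $r$ and $\delta>0$ such that, for every smooth probability measure $\mu$ with $\|\mu-\rho(\bar u)\|_{C^r}<\delta$, the optimal plan between $\mu$ and $\nu$ is unique and is induced by a smooth diffeomorphism of $M$.

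In particular, this conclusion holds for all smooth $\mu$ sufficiently close to $\nu$ in some $C^r$ norm.
\end{theorem}

\begin{proof}
We may assume $\bar u\in\mathcal F$. The space $\mathcal F$ is tame, being a tame direct summand of $C^\infty(M)$. The map $u\mapsto\rho(u)-\rho(\bar u)$ sends $\mathcal O$ into $\mathcal F$, and it is smooth and tame because it is a nonlinear differential operator \cite[Section II.2.2]{ham}.

By Lemmas \ref{lin} and \ref{tame}, its derivative is bijective at every $u\in\mathcal O$. By (\ref{est}) and the Sobolev embedding theorem, the inverses are tame. They are continuous by (\ref{est}) and the identity
\begin{equation*}
L_u^{-1}f-L_{u'}^{-1}f'=L_u^{-1}\big(f-f'+(L_{u'}-L_u)L_{u'}^{-1}f'\big).
\end{equation*}
The image of the map therefore contains a neighbourhood of $0$ in $\mathcal F$, and any such neighbourhood contains a $C^r$ ball for some $r$.

For $\mu-\rho(\bar u)$ in this ball, we obtain a regular $u$ with $\rho(u)=\mu$, that is, $(F_1^u)_\#\mu=\nu$. Lemma \ref{calib} completes the proof. The last assertion is the case $\bar u=0$.
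\end{proof}

Since $c$ is symmetric, the roles of $\mu$ and $\nu$ can be exchanged. We have not determined the least possible $r$, and we do not know whether closeness in $C^0$ suffices for continuity. We close with an example, containing singular minimizing geodesics, in which both main theorems apply.

\begin{example}
On the torus $(\R/2\pi\mathbb Z)^3$, let $X_1=\partial_1$ and $X_2=\partial_2+\cos x_1\,\partial_3$. Condition \textbf{(H)} holds, and the integral curves of $X_2$ in $\{\sin x_1=0\}$ are singular and locally minimizing.

If $\bar u$ depends only on $x_1$, then $F_t^{\bar u}(x)=(x_1+t\bar u'(x_1),x_2,x_3)$, so $\bar u$ is regular whenever $\bar u''>-1$. Let $\bar\mu$ and $\nu$ be any smooth probability measures whose densities depend only on $x_1$. The increasing diffeomorphisms of the circle which carry one density to the other form a one-parameter family, and one of them has a lift with mean displacement zero. That one has the form $x_1+\bar u'(x_1)$ with $\bar u''>-1$.

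By Theorem \ref{smooth}, the optimal map to $\nu$ remains a smooth diffeomorphism under all sufficiently small smooth perturbations of $\bar\mu$, including those which depend on all three variables. On the other hand, Theorem \ref{main} shows that a suitable smooth modification of $\nu$ inside an arbitrarily small ball gives a marginal with no continuous optimal map from $\nu$.
\end{example}

\begin{thebibliography}{99}
\bibitem{abb} A. Agrachev, D. Barilari and U. Boscain. \emph{A Comprehensive Introduction to Sub-Riemannian Geometry}. Cambridge University Press, 2019.
\bibitem{al} A. Agrachev and P. Lee. Optimal transportation under nonholonomic constraints. \emph{Trans. Amer. Math. Soc.} 361 (2009).
\bibitem{ar} L. Ambrosio and S. Rigot. Optimal mass transportation in the Heisenberg group. \emph{J. Funct. Anal.} 208 (2004).
\bibitem{br} D. Barilari and L. Rizzi. Sub-Riemannian interpolation inequalities. \emph{Invent. Math.} 215 (2019).
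\bibitem{bel} A. Bella\"iche. The tangent space in sub-Riemannian geometry. In \emph{Sub-Riemannian Geometry}, Progr. Math. 144, Birkh\"auser, 1996.
\bibitem{bren} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{caf} L. Caffarelli. The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.} 5 (1992).
\bibitem{cllw} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu. Hausdorff dimension of the singular set in optimal transport. arXiv:2610.28228 (2026).
\bibitem{del} P. Delano\"e. Gradient rearrangement for diffeomorphisms of a compact manifold. \emph{Differential Geom. Appl.} 20 (2004).
\bibitem{df} G. De Philippis and A. Figalli. Partial regularity for optimal transport maps. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 121 (2015).
\bibitem{fr} A. Figalli and L. Rifford. Mass transportation on sub-Riemannian manifolds. \emph{Geom. Funct. Anal.} 20 (2010).
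\bibitem{frv} A. Figalli, L. Rifford and C. Villani. Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds. \emph{Tohoku Math. J.} 63 (2011).
\bibitem{gav} B. Gaveau. Principe de moindre action, propagation de la chaleur et estim\'ees sous elliptiques sur certains groupes nilpotents. \emph{Acta Math.} 139 (1977).
\bibitem{ham} R. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982).
\bibitem{hor} L. H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.} 119 (1967).
\bibitem{jer} D. Jerison. The Poincar\'e inequality for vector fields satisfying H\"ormander's condition. \emph{Duke Math. J.} 53 (1986).
\bibitem{kl} B. Khesin and P. Lee. A nonholonomic Moser theorem and optimal transport. \emph{J. Symplectic Geom.} 7 (2009).
\bibitem{kn} J. J. Kohn and L. Nirenberg. Non-coercive boundary value problems. \emph{Comm. Pure Appl. Math.} 18 (1965).
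\bibitem{loeper} G. Loeper. On the regularity of solutions of optimal transportation problems. \emph{Acta Math.} 202 (2009).
\bibitem{mtw} X.-N. Ma, N. Trudinger and X.-J. Wang. Regularity of potential functions of the optimal transportation problem. \emph{Arch. Ration. Mech. Anal.} 177 (2005).
\bibitem{mc} R. McCann. Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.} 11 (2001).
\bibitem{oa} OpenAI. Uniform bi-H\"older transport from weak MTW. Preprint, github.com/openai/math (2026).
\bibitem{pass} B. Pass. Regularity of optimal transportation between spaces with different dimensions. arXiv preprint (2010).
\bibitem{rs} L. Rizzi and G. Stefani. Failure of curvature-dimension conditions on sub-Riemannian manifolds via tangent isometries. \emph{J. Funct. Anal.} 285 (2023).
\bibitem{v} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\end{thebibliography}

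\end{document}
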